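# The correlation length of the planar random field Ising model and the affine curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the logarithm of the correlation length of the two-dimensional random field Ising model at zero temperature, to leading order. As the field strength $\varepsilon$ tends to zero, the influence of the boundary on the spin at the origin drops from $1$ to $0$ at distance $\exp((\kappa+o(1))\varepsilon^{-4/3})$. Previously only the order of the exponent was known. For arbitrary periodic ferromagnetic nearest-neighbour couplings, $\kappa$ is a universal multiple of the extinction time of the affine curvature flow, started from a convex set of effective fluxes given by a cell formula. The proof iterates this homogenisation step across scales.

## 1. Introduction

An arbitrarily weak random field destroys long-range order in the two-dimensional Ising model. This was predicted by Imry and Ma [IM] and proved by Aizenman and Wehr [AW]. The influence of the boundary is now known to decay exponentially [DX, AHP].

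For a field of small strength $\varepsilon$, the decay only sets in at a very large distance, the *correlation length*. Ding and Wirth [DW] proved that at zero temperature this length lies between $\exp(C^{-1}\varepsilon^{-4/3})$ and $\exp(C\varepsilon^{-4/3})$. Their constant depends on the level of influence used to define the length. These bounds leave open whether the exponent has a limiting constant, and whether order is lost gradually or abruptly on this scale. We answer both questions.

### Main results

Precise statements are in Section 5.

*The transition.* Let $m(N,\varepsilon)$ be the probability that the ground states in $[-N,N]^2$ with plus and minus boundary conditions differ at the origin. We find $\kappa\in(0,\infty)$ such that, if $\varepsilon^{4/3}\log N\to t$, then
$$m(N,\varepsilon)\to1\quad\text{for }t<\kappa,\qquad m(N,\varepsilon)\to0\quad\text{for }t>\kappa .$$

*The cell formula.* Finding a ground state is a minimum cut problem [PR]. Its dual is a flow problem in which the couplings are capacities and the random field supplies sources. Gladbach, Kopfer, Maas and Portinale [GKMP] describe convex flow problems on periodic graphs by a cell formula over microscopic divergence-free fields with prescribed effective flux. Without sources, this formula yields a convex set $K_{\rm hom}\subset\mathbb R^2$ of attainable effective fluxes. For unit couplings it is the square $[-1,1]^2$.

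*Homogenisation across scales.* The sources use up capacity on every scale. We therefore pose a cell problem on each band of scales, and use its set of effective fluxes as the constraint for the next band. At length $\exp(t\varepsilon^{-4/3})$, the resulting set is obtained from $K_{\rm hom}$ by moving its boundary inwards, for time $t$, with speed
$$a\cdot(\text{curvature})^{1/3}.$$
Here $a$ is a universal constant. The constant $\kappa$ is the time at which the set shrinks to a point.

### Related works

The bounds of [DW] are related to the $(\log N)^{3/4}$ matching theorem of Leighton and Shor [LS]; see also [Ta]. They were extended to all subcritical temperatures in [DHX].

Otto, Palmieri and Wagner [OPW] proved that the leading constant exists in a geometrically linearised model of curves in a Brownian potential; a quantitative version is in [OP]. Cheng, Otto and Palmieri [COP] obtained the asymptotics of the planar isoperimetric problem with a white-noise volume term, and [COPW] transfers this to min-max matching. These are the closest earlier results. To our knowledge they concern the Euclidean perimeter, and they do not determine the lattice constant or the decay of $m$. Section 6 treats the isotropic case in the form we need, and we claim no novelty for the existence of an isotropic constant.

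We borrow two further ideas. Monotonicity and affine invariance single out the affine curvature flow, as in the axiomatic theory of [AGLM]. The adaptive construction in Section 9.3 is a version of the one in [DW], and uses the energy difference of [AW]. The new point there is to run it against a renormalised surface tension.

### Organisation of the paper

Sections 2 and 3 introduce the discrete and continuous settings, and Section 4 the cell problem. Section 5 states the main results. Section 6 analyses the cell problem for discs. Sections 7 and 8 prove the lower and upper bounds for general convex sets, and Section 9 applies them to the Ising model.

### 1.1. Sketch of the proof

This outline is informal.

A band of $T\sim\varepsilon^{-4/3}$ logarithmic scales changes the set of effective fluxes by an amount of order one. Fluctuations of the cell problem are only of order $\varepsilon\sqrt T\sim\varepsilon^{1/3}$, uniformly over all cells. Consecutive bands can therefore be glued.

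White noise is invariant under area-preserving linear maps, so the behaviour of discs determines that of ellipses. Inscribed ellipses then bound the erosion of a smooth convex set from above. Circumscribed ellipses with the right curvature need not exist. For the opposite bound we instead write a disc as a Minkowski combination of the given set and a second smooth set.

Before the extinction time, no set of spins gains energy by flipping. Just before that time, switching the boundary condition is already very cheap. If $m$ remained positive at later times, one could construct a domain on which switching is expensive, which is a contradiction.

## 2. The discrete setting

### 2.1. Ground states

Fix $q\in\mathbb N$ and couplings $c_e>0$ on the nearest-neighbour edges of $\mathbb Z^2$, invariant under $q\mathbb Z^2$. Let $(h_x)$ be independent standard Gaussians. For a finite set $V\subset\mathbb Z^2$, let $\partial V$ be its edge boundary. We write $h(V)$ and $c(\partial V)$ for the sums of $h$ and $c$ over these sets. Constants $C$ may change from line to line, and in lattice statements they may depend on the couplings.

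For finite $U$ and $s\in\{\pm1\}^U$, extended by $\pm1$ outside $U$, set
$$H^\pm_U(s)=-\sum_{e=xy:\ e\cap U\ne\emptyset}c_es_xs_y-\varepsilon\sum_{x\in U}h_xs_x .$$
Let $E^\pm(U)$ be the minimum and $s^{\pm,U}$ the almost surely unique minimiser. Let $\mathcal D(U)$ be the set where the two minimisers differ. Standard monotonicity in the boundary condition gives $s^{-,U}\le s^{+,U}$ and
$$\mathcal D(U)\cap U'\subset\mathcal D(U')\qquad\text{for }U'\subset U. \tag{2.1}$$
With $\Lambda_N=[-N,N]^2\cap\mathbb Z^2$, define
$$m(N,\varepsilon)=\mathbb P\big(0\in\mathcal D(\Lambda_N)\big),\qquad Y_N=\max_{\emptyset\ne V\subset\Lambda_N}\frac{|h(V)|}{c(\partial V)} .$$
The correlation length at level $m\in(0,1)$ is $\psi(m,\varepsilon)=\min\{N:m(N,\varepsilon)\le m\}$.

Flipping $V$ in a constant configuration changes the energy by $2(c(\partial V)\pm\varepsilon h(V))$. Hence
$$\varepsilon Y_N<1\quad\Longrightarrow\quad s^{\pm,\Lambda_N}\equiv\pm1. \tag{2.2}$$

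**Theorem 2.1** (Ding–Wirth [DW]). *For $N\ge3$, the expectation of $\max h(V)/|\partial V|$, taken over connected sets with $0\in V\subset\Lambda_N$, lies between $C^{-1}(\log N)^{3/4}$ and $C(\log N)^{3/4}$.*

Since $|V|^{1/2}\le|\partial V|$, both this maximum and $Y_N$ are $C$-Lipschitz functions of $h$. Splitting $V$ into components and applying Gaussian concentration to the translates of the maximum, we obtain
$$C^{-1}(\log N)^{3/4}\le\mathbb EY_N\le C(\log N)^{3/4}. \tag{2.3}$$

### 2.2. Effective fluxes

A *body* is a nonempty compact convex set $K\subset\mathbb R^2$, and $\sigma_K$ denotes its support function. We write $B_\rho$ for the closed disc of radius $\rho$ about the origin, $B=B_1$, and $v^\perp=(v_2,-v_1)$.

The effective flux of a $q\mathbb Z^2$-periodic antisymmetric edge function $J$ is
$$\mathrm{Eff}(J)=q^{-2}\sum_{x\in\{1,\dots,q\}^2}\big(J(x,x+e_1),\,J(x,x+e_2)\big).$$
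The cell formula of [GKMP], applied to capacity constraints, gives the body
$$K_{\rm hom}=\{\mathrm{Eff}(J):\ J\text{ periodic},\ \operatorname{div}J=0,\ |J|\le c\}. \tag{2.4}$$
It is symmetric about the origin and has nonempty interior.

A *lattice curve* is a path $\gamma$ in the dual lattice $\mathbb Z^2+(\frac12,\frac12)$. Its weight $c(\gamma)$ is the sum of the couplings of the edges it crosses. Let $d$ be the associated distance between dual vertices.

**Lemma 2.2** (Duality). *We have $d(x,y)\ge\sigma_{K_{\rm hom}}((y-x)^\perp)-C$. Moreover, $d(x,y)=\sigma_{K_{\rm hom}}((y-x)^\perp)+o(|y-x|)$ uniformly as $|y-x|\to\infty$.*

*Proof.* Periodic divergence-free fields with effective flux $\xi$ correspond to stream functions $\chi$ on the dual lattice for which $\chi(z)-\xi\cdot z^\perp$ is periodic. The constraint $|J|\le c$ says that $\chi$ is $1$-Lipschitz for $d$. This gives the first claim.

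Fix a dual vertex $z_0$. By subadditivity and periodicity, there is a norm with $d(x,y)=\|y-x\|+o(|y-x|)$ and $d(z_0,z_0+y)\ge\|y\|$ for $y\in q\mathbb Z^2$. If $\xi\cdot y^\perp\le\|y\|$ for all $y$, then
$$\chi(z)=\inf_{y\in q\mathbb Z^2}\big(\xi\cdot y^\perp+d(z_0+y,z)\big)$$
is finite and is a stream function as above. Hence $\xi\in K_{\rm hom}$. It follows that $\|y\|\le\sigma_{K_{\rm hom}}(y^\perp)$, and the first claim gives equality. ∎

## 3. The continuous setting

Let $W$ be white noise on $\mathbb R^2$, with $h_x=W(x+[-\frac12,\frac12]^2)$. Let $g_r$ be the centred Gaussian density with covariance $r^2I$, and put $W_r=W*g_r$. We call $r$ the *cutoff*.

Curves are Lipschitz and oriented. We write $|\gamma|$ for the length of $\gamma$ and $[\gamma]$ for its displacement. Let $w_\gamma$ be the winding number of $\gamma$ after it is closed by its chord. This function vanishes outside the convex hull of $\gamma$, and the Sobolev inequality in $BV$ gives $\|w_\gamma\|_{L^2}\le|\gamma|$. Define the enclosed noise by
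$$A_r(\gamma)=\int w_\gamma W_r,\qquad A_0(\gamma)=W(w_\gamma).$$
If $\gamma$ is cut into pieces $\gamma_i$, and $P$ is the polygon through the division points, then
$$A_r(\gamma)=\sum_iA_r(\gamma_i)+A_r(P). \tag{3.1}$$

A functional $X$ of $W$ is *$M$-Lipschitz* if adding $f\in L^2$ to $W$ changes it by at most $M\|f\|_{L^2}$. Examples are suprema and infima of $\pm A_r(\gamma)+\phi(\gamma)$ over curves of length at most $M$, with $\phi$ deterministic. Gaussian concentration states that
$$\mathbb P(|X-\mathbb EX|>u)\le2e^{-u^2/(2M^2)}.$$
For $n$ such functionals it gives
$$\mathbb E\Big(\max_i|X_i-\mathbb EX_i|-CM\sqrt{\log 2n}\Big)_+\le CM. \tag{3.2}$$

**Lemma 3.1** (Invariance and monotonicity).

1. *The law of $A_r$ is invariant under translations and rotations, and $A_{\lambda r}(\lambda\,\cdot)$ has the law of $\lambda A_r$.*
2. *For any family of curves and any deterministic $\phi$, the quantity $\mathbb E\sup_\gamma(A_r(\gamma)+\phi(\gamma))$ is nonincreasing in $r$. The same holds for Gaussian kernels with general covariance matrices, ordered as quadratic forms.*

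*Proof.* The first part follows from the symmetries of white noise. For the second, the smoother field evaluated at $\gamma$ is a Gaussian average of the rougher field evaluated at the translates $\gamma+y$. Move the supremum inside this average and use stationarity. ∎

**Lemma 3.2** (Change of cutoff). *Let $0<r\le\ell\le L$. There is a $C$-Lipschitz functional $Z\ge0$, with $\mathbb EZ\le C\sqrt{1+\log(L/r)}$, such that the following hold for closed curves $\gamma$ in $B_L$.*

1. *If $\gamma$ is a polygon with $n$ sides of length at most $4\ell$, then $|A_r(\gamma)-A_\ell(\gamma)|\le Zn\ell$.*
2. *$|A_\ell(\gamma)|\le Z|\gamma|\operatorname{diam}(\gamma)/\ell$.*
3. *If $\ell=1$ and $\gamma$ is a lattice curve, then $|A_0(\gamma)-A_1(\gamma)|\le Z|\gamma|$.*

*Proof.* By the heat equation,
$$W_r-W_\ell=\operatorname{div}\beta,\qquad\beta=-\int_r^\ell u\,\nabla W_u\,du .$$
Thus $A_r(\gamma)-A_\ell(\gamma)$ is the sum of the fluxes $\Phi_e$ of $\beta$ through the sides $e$ of $\gamma$. The convolution of $\nabla g_u$ with length measure on $e$ has $L^2$ norm at most $C|e|^{1/2}u^{-3/2}$. So $\Phi_e$ is a centred Gaussian with standard deviation at most $C\ell$ when $|e|\le4\ell$. Likewise, $\ell W_\ell(x)$ has bounded variance.

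Rescale so that $r=1$. Both families are Lipschitz in their parameters, namely the endpoints of $e$ and the point $x$. By Sobolev embedding, the Lipschitz constants have expectation at most $(2L)^C$. Apply (3.2) on a net of mesh $(2L)^{-C'}$. This bounds the expectation of
$$Z=\sup_e|\Phi_e|/\ell+C\ell\sup_{B_L}|W_\ell|$$
as required. Part 1 follows, and part 2 follows from $\|w_\gamma\|_{L^1}\le C\operatorname{diam}(\gamma)\,|\gamma|$.

The variance bound for $\Phi_e$ also holds with $r=0$. For part 3, add to $Z$ the maximum of these fluxes over the $O(L^2)$ dual edges in $B_L$. ∎

We record a consequence of part 2. Consider two curves that are both closed or have the same endpoints. Suppose each is cut into $n$ pieces of length at most $Cb$, where $b\ge1$, and corresponding division points are within distance $1$. The curves then differ by $n$ loops of length $O(b)$, so
$$|A_1(\gamma)-A_1(\gamma')|\le CZnb^2. \tag{3.3}$$

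Call $\gamma$ *admissible* if it starts in $B$ and $|\gamma|\le1$. For $T,\rho\ge0$, set
$$R(T,\rho)=\mathbb E\sup_{\gamma\text{ admissible}}\big(A_{e^{-T}}(\gamma)+\rho\,|[\gamma]|\big).$$

**Lemma 3.3** (A priori bounds). *We have $\rho\le R(T,\rho)\le\rho+C(1+T)^{3/4}$. For large $T$, also $R(T,0)\ge C^{-1}T^{3/4}$.*

*Proof.* A unit segment gives $R\ge\rho$, so it suffices to treat $\rho=0$.

Dilate by $N=e^T$, close $\gamma$ by its chord, and approximate it by a closed lattice curve $\gamma'$ of length $O(N)$. By (3.3) and Lemma 3.2, $A_1(\gamma)\le A_0(\gamma')+CZN$. Decomposing $w_{\gamma'}$ into level sets gives $A_0(\gamma')\le CY_{\lceil CN\rceil}|\gamma'|$. The upper bound now follows from (2.3).

Conversely, the boundary contours of subsets of $\Lambda_N$ have lengths between $1$ and $CN^2$. Group them by the integer part of the logarithm of their length. Lemma 3.1, Lemma 3.2 and (3.2) give
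$$\mathbb EY_N\le CR(3\log N,0)+C\sqrt{\log N}$$
for large $N$. Apply (2.3) again. ∎

## 4. The cell problem

For a body $K$, write
$$\sigma_K(\gamma)=\int\sigma_K(\dot\gamma^\perp),\qquad\sigma_K[\gamma]=\sigma_K([\gamma]^\perp)\le\sigma_K(\gamma).$$
Suppose a vector field takes values in $K$ and has divergence $W_r$. By the divergence theorem, its flux across the chord of $\gamma$ is at most $\sigma_K(\gamma)-A_r(\gamma)$. Thus every curve restricts the possible effective fluxes. We formulate the cell problem through these restrictions.

**Definition 4.1.** For bodies $K,K'$ and $T\ge0$, let
$$F_T(K,K')=\mathbb E\sup_{\gamma\text{ admissible}}\big(A_{e^{-T}}(\gamma)+\sigma_{K'}[\gamma]-\sigma_K(\gamma)\big).$$

Constant curves show that $F_T\ge0$. Note also that $R(T,\rho)=F_T(\{0\},B_\rho)$ and $F_T(K,K)\le R(T,0)$.

**Lemma 4.2** (Properties of $F_T$).

1. *$F_T(K,K')$ is nondecreasing in $T$ and $K'$, and nonincreasing in $K$. It is $1$-Lipschitz in each body for the Hausdorff distance, and invariant under a common translation or rotation. Moreover, $F_T(K+B_y,K'+B_y)\le F_T(K,K')$.*
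2. *$F_T\big(K,\operatorname{conv}\bigcup_{i=1}^nK_i\big)\le\max_iF_T(K,K_i)+C\sqrt{\log2n}$.*
3. *If $\det\Theta=1$, $\|\Theta\|\le D$ and $T\ge2\log D$, then $F_{T-2\log D}(\Theta K,\Theta K')\le D\,F_T(K,K')$.*

*Proof.* Part 1 follows from the definition and Lemma 3.1. Part 2 follows from (3.2).

For part 3, the map $\Theta$ preserves the law of $W$, and $\sigma_{\Theta K}(\Theta\gamma)=\sigma_K(\gamma)$. It transforms the covariance $r^2I$ into $r^2\Theta\Theta^{\mathsf T}\le(Dr)^2I$. Since $\|\Theta^{-1}\|\le D$, every curve of length at most $1/D$ starting in $B_{1/D}$ is the image of an admissible curve. Apply Lemma 3.1(2) and dilate by $D$. ∎

**Lemma 4.3** (Gluing). *There is a constant $C_0$ such that, for $S+T\ge1$ and $\delta=F_S(K,K')+C_0\sqrt{S+T}$,*
$$F_{S+T}(K+B_\delta,K'')\le F_T(K',K'')+\delta e^{-T}+C .$$

*Proof.* Put $\ell=e^{-T}$ and $r=e^{-S}\ell$. Cover $B_2$ by $Ce^{2T}$ discs of radius $\ell$. For each disc, take the supremum of
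$$\ell^{-1}\big(A_r(\gamma)+\sigma_{K'}[\gamma]-\sigma_K(\gamma)\big)$$
over curves of length at most $\ell$ starting in it. This is a $1$-Lipschitz functional with mean $F_S(K,K')$. Let $X\ge0$ be the largest of these suprema.

Cut an admissible curve $\gamma$ into $n\le|\gamma|/\ell+1$ pieces of length at most $\ell$. The polygon $P$ through the division points is admissible, and $[P]=[\gamma]$. Divide its closing chord into $n$ equal parts. Then (3.1) and Lemma 3.2(1) give
$$A_r(\gamma)-\sigma_K(\gamma)\le A_\ell(P)-\sigma_{K'}(P)+(X+2Z)(|\gamma|+\ell).$$
Add $\sigma_{K''}[\gamma]-\delta|\gamma|$ to both sides. The error term becomes at most $2(X+2Z-\delta)_++\delta\ell$. By (3.2), $\mathbb E(X+2Z-\delta)_+\le C$ if $C_0$ is large enough. ∎

We use three consequences. First, the Lipschitz dependence on $K$ gives
$$F_{S+T}(K,K'')\le F_T(K',K'')+2F_S(K,K')+C\sqrt{S+T}. \tag{4.1}$$
Second, taking $K'=K$ gives, for fixed $S$ and $T\ge1$,
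$$F_T\le F_{T+S}\le F_T+C_S\sqrt T. \tag{4.2}$$
Third, apply Lemma 4.3 with $K=\{0\}$ and $K'=K''=B_\rho$, using $T$ fine scales and $\log T$ coarse scales. With Lemma 3.3, this gives
$$F_T\big(B_{R(T,\rho)+C\sqrt T},\,B_\rho\big)\le C\log T\qquad(T\ge2,\ \rho\le T). \tag{4.3}$$

**Definition 4.4.** For $t>0$, put $T=t\varepsilon^{-4/3}$ and $r=e^{-T}$. We write $K\rhd_tK'$, and say that $K$ *carries* $K'$ for time $t$, if
$$\lim_{\varepsilon\to0}\varepsilon F_T(K/\varepsilon,K'/\varepsilon)=0 .$$
For a unit vector $v$, the *effective surface tension* is
$$\tau_t(K,v)=\inf_{M\ge1}\limsup_{\varepsilon\to0}\ \mathbb E\min\big\{\sigma_K(\gamma)-\varepsilon A_r(\gamma):\ \gamma\text{ from }0\text{ to }v,\ |\gamma|\le M\big\}.$$

Dilating by $1/M$ and using (4.2), we see that for every $M$,
$$K\rhd_tK'\quad\Longrightarrow\quad\liminf_{\varepsilon\to0}\mathbb E\min\{\cdots\}\ge\sigma_{K'}(v^\perp), \tag{4.4}$$
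where the minimum is the one in the definition of $\tau_t(K,v)$.

## 5. Main results

For a smooth body, $\operatorname{rad}_K=\sigma_K+\sigma_K''$ is the radius of curvature as a function of the outer normal. We recall the basic theorem on the affine curvature flow.

**Theorem 5.1** (Sapiro–Tannenbaum [ST], Andrews [An]). *Let $K$ be a body with nonempty interior. There are a unique $t_*(K)\in(0,\infty)$ and a unique smooth family $(K_t)_{0<t<t_*(K)}$ of smooth bodies of positive curvature such that*
$$\partial_t\sigma_{K_t}=-\operatorname{rad}_{K_t}^{-1/3},$$
*$K_t\to K$ in Hausdorff distance as $t\downarrow0$, and $K_t$ shrinks to a point as $t\uparrow t_*(K)$.*

By uniqueness, the flow preserves symmetry about the origin, and $t_*(\lambda\Theta K)=\lambda^{4/3}t_*(K)$ whenever $\det\Theta=1$.

**Theorem 5.2** (Homogenisation across scales). *There is a universal constant $a\in(0,\infty)$ with the following property. Let $K$ be a symmetric body with nonempty interior, and let $0<t<t_*(K)/a$. Then:*

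1. *(lower bound) $K\rhd_tK_{at}$;*
2. *(upper bound) $\tau_t(K,v)\le\sigma_{K_{at}}(v^\perp)$ for every unit vector $v$.*

*In particular, by (4.4), equality holds in part 2.*

**Theorem 5.3** (The correlation length). *Let $\kappa=t_*(K_{\rm hom})/a$. Suppose that $\varepsilon\to0$ and $\varepsilon^{4/3}\log N\to t$.*

1. *If $t<\kappa$, then $s^{\pm,\Lambda_N}\equiv\pm1$ with probability tending to one.*
2. *If $t>\kappa$, then $m(N,\varepsilon)\to0$.*

*Consequently, for every $m\in(0,1)$,*
$$\lim_{\varepsilon\to0}\varepsilon^{4/3}\log\psi(m,\varepsilon)=\frac{t_*(K_{\rm hom})}{a}.$$
*Moreover, $Y_N/(\log N)^{3/4}\to\kappa^{-3/4}$ in probability as $N\to\infty$.*

**Remark 5.4.** The couplings enter only through $K_{\rm hom}$, up to area-preserving linear maps. For example, constant horizontal and vertical couplings $c_1,c_2$ give
$$\kappa=(c_1c_2)^{2/3}\,t_*([-1,1]^2)/a .$$
The constant $a$ is defined by a limit in Section 6, and we have no closed form for it. We expect it to equal the constant of [OPW], but we neither prove nor use this. We do not treat positive temperature.

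## 6. Analysis of the cell problem for discs

We first record an elementary fact. Take an ellipse with horizontal semi-axis $p$ and vertical semi-axis $p'\le p$. It lies inside its osculating disc at the top point, which has radius $\varrho=p^2/p'$. Indeed, with the origin at the centre of that disc,
$$(p\sin\theta)^2+(\varrho-p'+p'\cos\theta)^2=\varrho^2-p'(\varrho-p')(1-\cos\theta)^2\le\varrho^2 .$$
For the ellipse $\operatorname{diag}(D,D^{-1})B_{R_0}$ with $D\ge1$, the osculating radius is $R_0D^3$.

Define the normalised loss of capacity
$$\alpha(T,\rho)=\rho^{1/3}\,\frac{R(T,\rho)-\rho}{T}.$$

**Proposition 6.1.** *The limit $a=\lim_{T\to\infty}\alpha(T,T^{4/5})$ exists and is finite. For every $u\ge1$,*
$$(1+C/u)^{-1/3}a\le\liminf_{T\to\infty}\alpha(T,uT^{3/4})\le\limsup_{T\to\infty}\alpha(T,uT^{3/4})\le a .$$

*Proof.* Let $T_0$ be large, and take
$$T\in[T_0^{1.1},T_0^{1.25}],\qquad\rho_0\in[T_0^{3/4},T_0^{4/5}],\qquad\rho\in[T^{3/4},T^{4/5}].$$

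*Step 1: Changing the radius.* Let $R_0=R(T_0,\rho_0)+C\sqrt{T_0}$, as in (4.3). By Lemma 3.3, $R_0\le\rho_0+CT_0^{3/4}\le\rho$. Set
$$D=(\rho/R_0)^{1/3},\qquad\Theta=\operatorname{diag}(D,D^{-1}),\qquad x=(R_0-\rho_0)/D,\qquad S=T_0-2\log D .$$
Translate $\Theta B_{R_0}$ so that its top point is $(\rho+x)e_2$. Its osculating radius there is $\rho$, so it lies in $B_{\rho+x}$. The same translate of $\Theta B_{\rho_0}$ contains $\rho e_2$. Hence (4.3) and Lemma 4.2 give
$$F_S(B_{\rho+x},\{\rho e_2\})\le CD\log T .$$
Now rotate, and take the convex hull of $\lceil7\rho\rceil$ equally spaced points on $\partial B_\rho$. This hull is within distance $1$ of $B_\rho$. Since $D\le T^{4/15}$, we obtain
$$F_S(B_{\rho+x},B_\rho)\le C\sqrt T .$$

*Step 2: Gluing.* By Lemma 4.2(1), the last bound persists when both radii are increased by the same amount. Apply (4.1) to $k=\lceil T/S\rceil$ bands, adding one fine band at a time. This gives $F_T(B_{\rho+kx},B_\rho)\le Ck\sqrt T$, and therefore
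$$R(T,\rho)\le\rho+kx+Ck\sqrt T .$$
We have
$$\frac{kT_0}{T}\le1+CT_0^{-1/10},\qquad\frac{\rho^{1/3}\sqrt T}{T_0}\le T_0^{-1/24},\qquad x\rho^{1/3}=(R_0-\rho_0)R_0^{1/3}.$$
Combining these estimates yields
$$\alpha(T,\rho)\le\big(1+CT_0^{-1/10}\big)\Big(1+\frac{CT_0^{3/4}}{\rho_0}\Big)^{1/3}\alpha(T_0,\rho_0)+CT_0^{-1/24}. \tag{6.1}$$

*Step 3: Convergence.* For $b(T)=\alpha(T,T^{4/5})$, inequality (6.1) gives
$$b(T)\le(1+CT_0^{-1/24})\,b(T_0)+CT_0^{-1/24}.$$
Since $1.1^2<1.25$, every $T\ge T_0^{1.1}$ can be reached from $T_0$ by successively taking powers with exponents in $[1.1,1.25]$. The errors along such a chain sum to $O(T_0^{-1/24})$. The last inequality therefore holds for all $T\ge T_0^{1.1}$, with a larger $C$. It follows that $\limsup b$ is finite and at most $\liminf b$.

For the upper bound in the statement, use (6.1) with $\rho_0=T_0^{4/5}$ and $\rho=uT^{3/4}$. For the lower bound, use it with $\rho_0=uT_0^{3/4}$ and $\rho=T^{4/5}$. ∎

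In the scaling of Definition 4.4, the radius $\rho=1/\varepsilon$ corresponds to $u=t^{-3/4}$, and
$$\varepsilon R(T,1/\varepsilon)=1+t\,\alpha(T,1/\varepsilon). \tag{6.2}$$

## 7. Proof of the lower bound

**Lemma 7.1** (Properties of $\rhd$).

1. *The relation $K\rhd_tK'$ is preserved by enlarging $K$, by shrinking $K'$, by Hausdorff limits, and by applying a common affine map of determinant one.*
2. *If $K\rhd_t\{\xi\}$ for all $\xi$ in a bounded set, then $K$ carries its closed convex hull for time $t$.*
3. *If $K\rhd_sK'$ and $K'\rhd_tK''$, then $K\rhd_{s+t}K''$.*
4. *If $K\rhd_tK'$, then $\lambda K\rhd_{\lambda^{4/3}t}\lambda K'$.*
5. *$B_{\rho+at\rho^{-1/3}}\rhd_tB_\rho$ for $0<t\le\rho^{4/3}$.*

*Furthermore, $a>0$.*

*Proof.* Since $\varepsilon\sqrt T\to0$, parts 1–3 follow from Lemma 4.2, (4.1) and (4.2). For part 4, replace $\varepsilon$ by $\varepsilon/\lambda$. For $\rho=1$, part 5 follows from (4.3), (6.2) and Proposition 6.1. The general case follows from part 4.

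Suppose that $a=0$. Then $B\rhd_tB$ for every integer $t\ge1$. Since
$$R(T,0)\le\varepsilon^{-1}+F_T(B/\varepsilon,B/\varepsilon),$$
we get $\limsup_TT^{-3/4}R(T,0)\le t^{-3/4}$ for all such $t$. This contradicts Lemma 3.3. ∎

Call a family of bodies *regular* if their support functions form a compact subset of $C^2(S^1)$ and their radii of curvature are positive.

**Lemma 7.2** (Short times). *Let $\mathcal K$ be a regular family and $a'>a$. There is $s_0>0$ such that, for $K\in\mathcal K$ and $0<s\le s_0$, the body $K$ carries for time $s$ some body $K'$ with*
$$\sigma_{K'}\ge\sigma_K-a's\operatorname{rad}_K^{-1/3}\quad\text{on }S^1 .$$

*Proof.* Choose $a_1>a$ and $\lambda<1$ with $a_1\lambda^{-1/3}\le a'$. Fix a unit vector $n$, let $z\in\partial K$ have outer normal $n$, and put $\varrho=\lambda\operatorname{rad}_K(n)$.

Consider the ellipse touching $\partial K$ from inside at $z$, with normal semi-axis $p'$ and tangential semi-axis $\sqrt{p'\varrho}$. For small $p'$, it has small diameter and lies in the tangent disc of radius $\varrho$. Near $z$, that disc lies in $K$. By compactness, one value of $p'$ makes the ellipse lie in $K$ for all $K\in\mathcal K$ and all $n$.

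Up to a rigid motion, the ellipse is $\operatorname{diag}(D,D^{-1})B_{R_0}$, where $R_0D^3=\varrho$ and $R_0$ ranges over a compact subset of $(0,\infty)$. For uniformly small $s$, Lemma 7.1(5) shows that $B_{R_0}$ carries the disc of radius $R_0-a_1sR_0^{-1/3}$. By affine invariance, $K$ therefore carries the point
$$z-a_1sR_0^{-1/3}D^{-1}n=z-a_1s\varrho^{-1/3}n .$$
Let $K'$ be the closed convex hull of these points as $n$ varies. ∎

*Proof of Theorem 5.2(1).* Choose $a<a'<a''$ and $t_1>0$ with $t_1+a''t<t_*(K)$. The bodies $K_u$ with $t_1\le u\le t_1+a''t$ form a regular family. By the flow equation, for uniformly small $s$,
$$\sigma_{K_{u+a''s}}\le\sigma_{K_u}-a's\operatorname{rad}_{K_u}^{-1/3}.$$
Lemma 7.2 thus gives $K_u\rhd_sK_{u+a''s}$. Composing finitely many such steps and using $K\supset K_{t_1}$, we get $K\rhd_tK_{t_1+a''t}$. Let $t_1\downarrow0$ and $a''\downarrow a$. ∎

## 8. Proof of the upper bound

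By its definition, $\tau_t(K,v)$ is nondecreasing in $K$, and
$$\tau_{\lambda^{4/3}t}(\lambda K,v)=\lambda\,\tau_t(K,v). \tag{8.1}$$

**Lemma 8.1** (Discs). *If $0<a'<a$, then $\tau_t(B_{1+a't},v)\le1$ for all sufficiently small $t$.*

*Proof.* Fix $t$ small. By Proposition 6.1, (6.2) and (4.2),
$$\varepsilon R(T-1,1/\varepsilon)\ge1+a't$$
for small $\varepsilon$. Fix $\eta\in(0,\frac1{10})$ and a finite $\eta$-net of $B_2$. For net points with $|y-x|\le1+2\eta$, let $X_{xy}$ be the supremum of $A_{e^{1-T}}$ over curves from $x$ to $y$ of length at most $1+2\eta$.

Joining the endpoints of an admissible curve to the net changes the enclosed noise by that of a quadrilateral. By Lemma 3.2, this change is $O(Z)$. Hence, by (3.2), for each $\varepsilon$ there is a deterministic pair $x,y$, at distance $d_0$, with
$$\varepsilon\,\mathbb EX_{xy}+d_0\ge1+a't-2\eta-o(1).$$
Lemma 3.3 gives $\varepsilon\,\mathbb EX_{xy}\le Ct^{3/4}+o(1)$, so $d_0\ge\frac12$. The expected minimum of $(1+a't)|\gamma|-\varepsilon A_{e^{1-T}}(\gamma)$ over these curves is at most
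$$(1+a't)(1+2\eta)-\varepsilon\,\mathbb EX_{xy}\le d_0+C\eta+o(1).$$
Apply a rigid motion and dilate by $1/d_0$. The curves now join $0$ to $v$ and have length at most $3$. The cutoff is at least $e^{-T}$. Lemma 3.1 gives $\tau_t(B_{1+a't},v)\le1+C\eta$, and $\eta$ is arbitrary. ∎

**Lemma 8.2** (Short times). *Let $\mathcal K$ be a regular family and $0<a'<a$. There is $s_0>0$ such that, for $K\in\mathcal K$, $0<s\le s_0$ and unit vectors $n=v^\perp$,*
$$\tau_s(K,v)\le\sigma_K(n)-a's\operatorname{rad}_K(n)^{-1/3}.$$

*Proof.* Put $\varrho=\operatorname{rad}_K(n)$. Choose $\lambda\in(0,\frac12)$, uniformly in $K$ and $n$, such that $\lambda\operatorname{rad}_K\le\varrho/2$ on $S^1$. Then
$$\sigma_{\widetilde K}=\frac{\varrho-\lambda\sigma_K}{1-\lambda}\quad\text{on }S^1$$
defines a body $\widetilde K$ with $\operatorname{rad}_{\widetilde K}(n)=\varrho$. As $K$ and $n$ vary, these bodies form a regular family. For every curve,
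$$\varrho|\gamma|-\varepsilon A_r(\gamma)=\lambda\big(\sigma_K(\gamma)-\varepsilon A_r(\gamma)\big)+(1-\lambda)\big(\sigma_{\widetilde K}(\gamma)-\varepsilon A_r(\gamma)\big). \tag{8.2}$$

Choose $0<a_-<a<a_+$ with $a_--(1-\lambda)a_+\ge\lambda a'$. For uniformly small $s$, Lemma 8.1 and (8.1) give
$$\tau_s(B_\varrho,v)\le\varrho-a_-s\varrho^{-1/3}.$$
By Lemma 7.2 and (4.4), the expected minimum for $\widetilde K$ is asymptotically at least $\sigma_{\widetilde K}(n)-a_+s\varrho^{-1/3}$, for every $M$.

The minimum of the left side of (8.2) is at least the weighted sum of the two minima on the right. Therefore
$$\lambda\tau_s(K,v)\le\varrho-a_-s\varrho^{-1/3}-(1-\lambda)\big(\sigma_{\widetilde K}(n)-a_+s\varrho^{-1/3}\big)\le\lambda\big(\sigma_K(n)-a's\varrho^{-1/3}\big).\qquad∎$$

**Lemma 8.3** (Gluing optimal curves). *Suppose that $\tau_t(K,u)\le\sigma_{K'}(u^\perp)$ for all unit vectors $u$. Then $\tau_{t+s}(K,v)\le\tau_s(K',v)$.*

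*Proof.* Constants in this proof may depend on $K$ and $K'$. Fix $M\ge1$ and $\eta\in(0,\frac14)$, and put
$$\ell=e^{-s\varepsilon^{-4/3}},\qquad r=e^{-t\varepsilon^{-4/3}}\ell,\qquad\mathcal Z=\{z\in\eta\mathbb Z^2:1\le|z|\le3\}.$$

*Step 1: Microstructures.* Choose $M'$ for which the hypothesis holds up to an error $\eta$ in the finitely many directions of $\mathcal Z$. For $y\in\eta\ell\mathbb Z^2\cap B_{M+1}$ and $z\in\mathcal Z$, minimise $\sigma_K-\varepsilon A_r$ over curves from $y$ to $y+\ell z$ of length at most $3M'\ell$.

There are $\exp(O(\varepsilon^{-4/3}))$ such problems. By Lemma 3.1 and (3.2), each minimum is at most $\sigma_{K'}(\ell z^\perp)+3\ell X$, for a single random variable $X\ge0$ with $\mathbb EX\le\eta+o(1)$.

*Step 2: The coarse curve.* Let $\gamma$ minimise $\sigma_{K'}-\varepsilon A_\ell$ among curves from $0$ to $v$ of length at most $M$. Set $x_0=0$, and let $x_{i+1}$ be the first subsequent point of $\gamma$ at distance $2\ell$ from $x_i$. This procedure stops at some $x_n$ with $n\le M/(2\ell)$.

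Round $x_i$ to a nearest point $y_i\in\eta\ell\mathbb Z^2$, and let $P$ be the polygon $y_0,\dots,y_n,v$. Then $(y_{i+1}-y_i)/\ell\in\mathcal Z$, and
$$\sigma_{K'}(P)\le\sigma_{K'}(\gamma)+C(\eta M+\ell).$$
The curves $P$ and $\gamma$ differ by $n+1$ loops of diameter $O(\ell)$ and total length $O(M)$. Parts 1 and 2 of Lemma 3.2 therefore give $|A_r(P)-A_\ell(\gamma)|\le CMZ$.

*Step 3: Gluing.* Replace each side of $P$ except the last by its optimal curve from Step 1. The resulting curve $\widetilde\gamma$ has length bounded independently of $\varepsilon$. By (3.1),
$$\sigma_K(\widetilde\gamma)-\varepsilon A_r(\widetilde\gamma)\le\sigma_{K'}(\gamma)-\varepsilon A_\ell(\gamma)+CM(X+\eta+\varepsilon Z)+C\ell .$$
Take expectations, let $\varepsilon\to0$ and then $\eta\to0$, and finally take the infimum over $M$. ∎

*Proof of Theorem 5.2(2).* Take $0<a''<a'<a$ and $t_1>0$ small. By Lemma 8.2 and the flow equation,
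$$\tau_s(K_u,v)\le\sigma_{K_{u+a''s}}(v^\perp)$$
for small $s$, uniformly for $u$ in compact subsets of $(0,t_*(K))$. By Lemma 8.3 and induction, $\tau_{t'}(K_{t_1},v)\le\sigma_{K_{t_1+a''t'}}(v^\perp)$ for all $0<t'\le t$.

We have $K\subset\lambda K_{t_1}$, where $\lambda\downarrow1$ as $t_1\downarrow0$. By (8.1),
$$\tau_t(K,v)\le\lambda\,\sigma_{K_{t_1+a''\lambda^{-4/3}t}}(v^\perp).$$
Let $t_1\downarrow0$ and $a''\uparrow a$. ∎

## 9. Proof of the asymptotics of the correlation length

Throughout this section $K=K_{\rm hom}$, and lengths are measured in lattice units.

### 9.1. Before extinction

**Proposition 9.1.** *Let $0<t<\kappa$ and $N\le\exp(t\varepsilon^{-4/3})$. For small $\varepsilon$,*
$$\mathbb P(\varepsilon Y_N\ge1)\le\exp(-\varepsilon^{-2}/C_t).$$

*Proof.* Choose $\lambda<1$ with $t<\lambda^{4/3}\kappa$. By Theorem 5.2, $\lambda K\rhd_t\{0\}$. Put $T=t\varepsilon^{-4/3}$ and $\ell=e^{\lceil T\rceil}$.

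For each integer $0\le k\le\lceil T\rceil$, cover $B_{2\ell}$ by discs of radius $e^k$. Use the monotonicity of $F_T$ in $T$, together with (4.2) and (3.2). We obtain $X\ge0$ with $\mathbb EX\to0$ such that
$$\varepsilon A_1(\gamma)\le\lambda\sigma_K(\gamma)+X(|\gamma|+1) \tag{9.1}$$
for every curve of length at most $\ell$ in $B_{2\ell}$.

A longer closed curve in $B_{2\ell}$ can be cut into at most $2|\gamma|/\ell$ pieces of length at most $\ell$. By Lemma 3.2, the polygon through the division points encloses noise $O(Z|\gamma|)$. After replacing $X$ by $C(X+\varepsilon Z)$, inequality (9.1) therefore holds for all closed curves in $B_{2\ell}$.

Now let $\gamma$ be a boundary contour of a set $V\subset\Lambda_N$, and fix a large integer $b$. Cut $\gamma$ into $\lceil|\gamma|/b\rceil$ pieces of length at most $b$, and let $P$ be the resulting closed polygon. If there is only one piece, $P$ is a point. In all cases, Lemmas 2.2 and 3.2 give
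$$\sigma_K(P)\le c(\gamma)+C|\gamma|/b,\qquad|A_0(\gamma)-A_1(P)|\le CZb|\gamma| .$$
Apply (9.1) to $P$ and sum over the contours of $V$, in either orientation. This yields
$$\varepsilon Y_N\le\lambda+C/b+CX+C\varepsilon Zb .$$
For large $b$, it follows that $\limsup\varepsilon\,\mathbb EY_N<1$. Since $\varepsilon Y_N$ is $C\varepsilon$-Lipschitz, concentration completes the proof. ∎

Together with (2.2), this proves Theorem 5.3(1).

### 9.2. Switching the boundary condition

For $N_0\in q\mathbb N$, a *block* is a square of side $N_0$ with corners in $(\frac12,\frac12)+N_0\mathbb Z^2$. We identify a block $Q$ with the sites it contains, and a side $\Sigma$ with the $N_0$ edges crossing it. Define
$$\iota(Q,\Sigma)=\min_{V\subset Q}\big(c(\partial V\,\triangle\,\Sigma)+\varepsilon h(V)\big).$$
Call $Q$ *$\delta$-good* if both of the following hold:

- $\varepsilon|h(V)|\le c(\partial V)$ for all $V\subset Q$;
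- $\iota(Q,\Sigma)\le\delta N_0$ for all four sides $\Sigma$.

**Proposition 9.2.** *For every $\delta>0$, there are $t_0<\kappa$ and $N_0=N_0(\varepsilon)$ with $\varepsilon^{4/3}\log N_0\to t_0$ such that, for small $\varepsilon$, a block fails to be $\delta$-good with probability at most $\exp(-\varepsilon^{-2}/C_\delta)$.*

*Proof.* Put $\eta=\delta/12$. Since the flow shrinks to the origin, we can choose $t_0<\kappa$ with $K_{at_0}\subset B_\eta$. By Theorem 5.2, there is an integer $M$ for which the limit superior defining $\tau_{t_0}(K,v)$ is at most $2\eta$ in the four axis directions.

Let $\ell$ be the least multiple of $q$ that is at least $\exp(t_0\varepsilon^{-4/3})$. Set $N_0=(n+4M)\ell$, where $n$ is a large fixed integer. Proposition 9.1 handles the first condition for goodness. For the second, we treat the bottom side; the other sides are handled in the same way. Shift coordinates so that $Q=[0,N_0]^2$.

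*Step 1: A cheap curve.* Let $p_i=((2M+i)\ell,\,2M\ell)$ for $0\le i\le n$. Join consecutive points by minimisers of $\sigma_K-\varepsilon A_1$ among curves of length at most $M\ell$. The concatenation $\gamma$ stays at distance at least $M\ell$ from the boundary of $Q$. By Lemma 3.1 and concentration, with probability tending to one,
$$\sigma_K(\gamma)-\varepsilon A_1(\gamma)\le3\eta N_0 .$$

*Step 2: A cheap lattice curve.* Sample $\gamma$ at arclength intervals $b$, round the sample points to dual vertices, and join them by $d$-geodesics. By Lemma 2.2, the weight of the new curve is at most $\sigma_K(\gamma)+o_b(1)MN_0+C_b$, where $o_b(1)\to0$ as $b\to\infty$. By (3.3) and Lemma 3.2(3), its enclosed noise $A_0$ differs from $A_1(\gamma)$ by $O(ZbMN_0)$.

Connect $p_0$ and $p_n$ to the two bottom corners by fixed lattice paths of length $4M\ell$. This adds weight $O(M\ell)$, and adds to the enclosed noise a centred Gaussian of standard deviation $O(N_0)$. Choose $b$ and $n$ large. We obtain a lattice curve $\widehat\gamma$ in $Q$, running from the left to the right bottom corner, such that with probability tending to one,
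$$c(\widehat\gamma)-\varepsilon A_0(\widehat\gamma)\le\delta N_0/2 .$$

*Step 3: Level sets.* The function $u=-w_{\widehat\gamma}$ is integer-valued on sites and vanishes outside $Q$. Assign the value $1$, instead of $0$, to the outer ends of the edges in $\Sigma$. The $c$-weighted total variation of $u$ is then at most $c(\widehat\gamma)$.

Decompose the sum of this variation and $\varepsilon\sum_xu(x)h_x$ into level sets. The set $\{u\ge1\}$ contributes at least $\iota(Q,\Sigma)$. Each set $V=\{u\ge k\}$ with $k\ge2$, or $V=\{u\le-k\}$ with $k\ge1$, contributes $c(\partial V)\pm\varepsilon h(V)$. These terms are nonnegative under the first condition for goodness.

Thus $\iota(Q,\Sigma)\le\delta N_0/2$ with probability tending to one. Since $\iota$ is $\varepsilon N_0$-Lipschitz, concentration gives the stated bound. ∎

Define the energy difference $G(U)=E^-(U)-E^+(U)$.

**Lemma 9.3.** *If $U$ is a finite union of $\delta$-good blocks, then $G(U)\le2\delta|\partial U|$.*

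*Proof.* Allow a separate boundary value on each edge of $\partial U$, and let $\Xi$ be the set of edges with value minus. The energy of the configuration with minus set $V\subset U$ equals $2\mathcal E(V,\Xi)$ plus a term independent of $(V,\Xi)$, where
$$\mathcal E(V,\Xi)=c(\partial V\,\triangle\,\Xi)+\varepsilon h(V).$$
Let $\Sigma\subset\partial U$ be a side of a block $Q\subset U$, with $\Sigma\cap\Xi=\emptyset$. Let $V'$ attain $\iota(Q,\Sigma)$. Submodularity of cuts gives
$$\mathcal E(V\cup V',\Xi\cup\Sigma)+\mathcal E(V\cap V',\emptyset)\le\mathcal E(V,\Xi)+\mathcal E(V',\Sigma).$$
The second term on the left is nonnegative because $V\cap V'\subset Q$. Hence switching $\Sigma$ from plus to minus raises $\min_V\mathcal E$ by at most $\delta N_0$. Switch all $|\partial U|/N_0$ sides in turn. ∎

### 9.3. After extinction

For fixed $U$, the function $G(U)$ is odd and Lipschitz in $h$. Almost everywhere,
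$$\frac{\partial G(U)}{\partial h_x}=2\varepsilon\,\mathbf 1_{\{x\in\mathcal D(U)\}}. \tag{9.2}$$
By (2.1), it follows that for $V\subset U$,
$$G(U\setminus V)-G(U)\ \text{ is nondecreasing in }h_x\text{ for every }x\in U\setminus V. \tag{9.3}$$

*Proof of Theorem 5.3(2).* Let $t>\kappa$ and $\delta>0$, and take $N_0$ from Proposition 9.2. Set
$$n=\big\lfloor\tfrac13(t-\kappa)\varepsilon^{-4/3}\big\rfloor,\qquad\theta=n^{-1/2},\qquad L=16\,n\,8^nN_0,\qquad\mu=q^{-2}m(N,\varepsilon).$$
Since $t_0<\kappa$ and $\log8<3$, we have $L\le N$ for small $\varepsilon$. Shift coordinates so that $[0,L]^2$ is tiled by blocks. For a function $f$ on $[0,L]$, let $U(f)$ be the union of those blocks whose centres $(x,y)$ satisfy $y>f(x)$.

*Step 1: An adaptive domain.* Start with $f=0$. For $k=0,\dots,n-1$, divide $[0,L]$ into $8^k$ equal intervals and visit them from left to right. At an interval $I$, define
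$$\Delta_I(x)=\theta\operatorname{dist}(x,I^c),\qquad V_I=U(f)\setminus U(f+\Delta_I).$$
Let $V_I^*\subset V_I$ consist of the blocks whose centres have $x$ in the middle half of $I$ and satisfy
$$\theta|I|/8<y-f(x)\le\theta|I|/4 .$$
This set contains at least $\theta|I|^2/32$ sites. If $h(V_I^*)<0$, replace $f$ by $f+\Delta_I$. Otherwise leave $f$ unchanged. Throughout the construction, $f\le4\theta L/7$.

The derivatives $\Delta_I'$ are mutually orthogonal in $L^2$. Hence the final function satisfies $\int|f'|^2\le n\theta^2L=L$, and so $\int|f'|\le L$. The final domain $U_\infty$ therefore has
$$|\partial U_\infty|\le5L+\int|f'|\le6L. \tag{9.4}$$

*Step 2: The conditional law.* If $f$ is raised at $I$, then $V_I^*$ leaves the domain. If it is not, the total height of all later tents above any point of $I$ is at most $\theta|I|/14$. So no later set $V_J$ meets $V_I^*$. In both cases, each $V_J$ is disjoint from all earlier test sets.

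Condition on the outcomes of the tests before $I$. This determines the current domain $U$ and the sets $V=V_I$ and $V^*=V_I^*$. On $U$, the field consists of independent standard Gaussians, except that it is conditioned to have nonnegative sum on certain disjoint subsets of $U\setminus V$.

This conditional law can be coupled above the unconditioned law, with equality on $V$. Indeed, on each such subset, replace the average of the field by its absolute value. By (9.3), the conditional expectation of the increment of $G$ at this step is therefore at least
$$\mathbb E\Big[\big(G(U\setminus V)-G(U)\big)\mathbf 1_{\{g<0\}}\Big],\qquad g=\frac{h(V^*)}{|V^*|^{1/2}}, \tag{9.5}$$
where the sets are fixed and the field is unconditioned.

*Step 3: The gain at one step.* The variable $G(U\setminus V)$ is centred and independent of $g$. The function $\varphi(g)=\mathbb E[G(U)\mid g]$ is odd. So (9.5) equals $\mathbb E[\varphi(g)\mathbf 1_{\{g>0\}}]$.

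Put $\omega=\varepsilon|V^*|^{1/2}$. By (9.2), $0\le\varphi'\le2\omega$. For a site $x\in V^*$ belonging to the period lattice, $U\subset x+\Lambda_N$, so (2.1) gives $\mathbb P(x\in\mathcal D(U))\ge m(N,\varepsilon)$. Such sites make up a fraction $q^{-2}$ of $V^*$. Thus $\mathbb E\varphi'(g)\ge2\mu\omega$.

Choose $u_0$ with $\mathbb P(g>u_0)=\mu/4$. Since $\varphi'$ is even and the Gaussian density is at most $1$,
$$\varphi(u_0)\ge\mathbb E\big[\varphi'(g)\mathbf 1_{\{0<g<u_0\}}\big]\ge\mu\omega-\frac{\mu\omega}{2}=\frac{\mu\omega}{2}.$$
Therefore (9.5) is at least $\mu^2\omega/8$, which is at least $C^{-1}\mu^2\varepsilon\theta^{1/2}|I|$.

*Step 4: Conclusion.* The initial value of $G$ is centred. Summing over all intervals gives
$$\mathbb EG(U_\infty)\ge C^{-1}\mu^2\varepsilon\,n\,\theta^{1/2}L=C^{-1}\mu^2\varepsilon\,n^{3/4}L .$$

There are only $\exp(O(\varepsilon^{-4/3}))$ blocks. By Proposition 9.2, all of them are $\delta$-good with probability tending to one. On this event, Lemma 9.3 and (9.4) give $G(U_\infty)\le12\delta L$. On its complement, $G(U_\infty)\le2c(\partial U_\infty)\le CL$.

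Since $\varepsilon n^{3/4}\to((t-\kappa)/3)^{3/4}$, we conclude that
$$\limsup_{\varepsilon\to0}m(N,\varepsilon)^2\le C\delta\,(t-\kappa)^{-3/4}.$$
The constant $C$ does not depend on $\delta$, so $m(N,\varepsilon)\to0$. ∎

It remains to deduce the last two assertions of Theorem 5.3. The limit for $\psi$ follows from parts 1 and 2, because $m(N,\varepsilon)$ is nonincreasing in $N$. For $Y_N$, take $\varepsilon=(t/\log N)^{3/4}$. If $t<\kappa$, Proposition 9.1 gives $\mathbb P(\varepsilon Y_N<1)\to1$. If $t>\kappa$, then (2.2) gives $\mathbb P(\varepsilon Y_N<1)\le m(N,\varepsilon)\to0$. This completes the proof of Theorem 5.3.
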